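\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{lemme}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Fix}{\mathrm{Fix}}

\title{The elementary classification of virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two finitely generated virtually free groups are elementarily equivalent if and only if they are $\forall\exists$-equivalent, as conjectured by Andr\'e. This completes the classification of these groups up to elementary equivalence. We also prove that virtually free groups are not homogeneous in general, and that amalgams and HNN extensions over finite groups preserve elementary embeddings.
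\end{abstract}

\maketitle

\section{Introduction}

In this paper, a \emph{virtually free} group is a finitely generated group containing a free subgroup of finite index. Two groups are \emph{elementarily equivalent} if they satisfy the same first-order sentences, and \emph{$\forall\exists$-equivalent} if they satisfy the same sentences of the form $\forall\bar x\,\exists\bar y\ \theta$ with $\theta$ quantifier-free. Sela \cite{Sel06} and Kharlampovich--Myasnikov \cite{KM06} proved that all non-abelian free groups are elementarily equivalent. At the other extreme, Andr\'e \cite{And21} proved that for co-Hopfian virtually free groups, $\forall\exists$-equivalence, elementary equivalence and isomorphism are the same relation. We remove the co-Hopf hypothesis from his theorem. Isomorphism must then be allowed after some explicit amalgamations, called legal extensions (see paragraph \ref{legal}).

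\begin{te}\label{main}
For arbitrary virtually free groups $G$ and $G'$, the following are equivalent.
\begin{enumerate}
\item $G$ and $G'$ are $\forall\exists$-equivalent.
\item $G$ and $G'$ are elementarily equivalent.
\item $G$ and $G'$ have isomorphic multiple legal extensions.
\end{enumerate}
\end{te}

The equivalence of (1) and (3) is the main theorem of \cite{And19}, where the equivalence with (2) is conjectured. Our contribution is $(3)\Rightarrow(2)$. Besides the co-Hopfian case, the conjecture was known for free products of finite groups and a free group \cite{Sel10}, and for pairs of torsion-generated groups under a condition on the normalizers of edge groups \cite{AP24}. Combined with the algorithm of \cite{And19}, Theorem \ref{main} shows that elementary equivalence of virtually free groups is decidable from finite presentations. It also shows that the two non-isomorphic $\forall\exists$-equivalent Coxeter groups of \cite{AP24} are elementarily equivalent.

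Theorem \ref{main} rests on the next two results.

\begin{te}\label{large}
A virtually free group is an elementary subgroup of each of its legal large extensions.
\end{te}

For example, $\mathrm{GL}_2(\Z)$ is an elementary subgroup of $\mathrm{GL}_2(\Z)\ast_{\{\pm1\}}(\{\pm1\}\times\Z)$. These inclusions were known to preserve $\exists\forall\exists$-formulas (see \cite{And19}, and \cite{AF22} for a generalization).

\begin{te}\label{graphs}
Let $\Delta$ be a finite graph of groups with finite edge groups and arbitrary vertex groups. Let $\Delta'$ be obtained by replacing each vertex group with an elementary extension. Then $\pi_1(\Delta)$ is an elementary subgroup of $\pi_1(\Delta')$.
\end{te}

Passing to common elementary extensions, we get that $A\ast_CB$ and $A'\ast_CB'$ are elementarily equivalent whenever $C$ is finite and $A\equiv A'$, $B\equiv B'$ with constants for the elements of $C$. For trivial $C$ this is a theorem of Sela \cite{Sel10}.

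We next turn to homogeneity. A group is \emph{homogeneous} if finite tuples that satisfy the same formulas always differ by an automorphism. Co-Hopfian virtually free groups are homogeneous \cite{And21}. Andr\'e conjectured that this fails for general virtually free groups, and counterexamples were known for formulas with at most three blocks of quantifiers \cite{And18,AP25}.

\begin{te}\label{homog}
There is a virtually free group of the form $(\Z/2\Z)^5\rtimes(\Z/5\Z\ast\Z/2\Z)$ that is not homogeneous.
\end{te}

All these results come from the proof of the following bound. For a tuple $\bar a$, we write $\|\bar a\|$ for the maximum of the $\|a_i\|$.

\begin{te}\label{bound}
Let $G$ act without inversion on a simplicial tree $T$, with finite quotient graph and finite edge stabilizers. Fix a vertex $o$ and set $\|g\|=d(o,go)$. For every formula $\varphi(\bar x,\bar y)$ of the language of groups there is a constant $c$ with the following property: if $G\models\exists\bar y\,\varphi(\bar a,\bar y)$, then $G\models\varphi(\bar a,\bar b)$ for some $\bar b$ with $\|\bar b\|\le c(1+\|\bar a\|)$.
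\end{te}

In particular, virtually free groups are \emph{elementarily bounded} in the sense of Debruille \cite{Deb26}. She proved such a bound for positive formulas in torsion-free hyperbolic groups, and related it to subgroups of ultrapowers defined by growth conditions, which go back to Ould Houcine. These subgroups are the groups $\Gamma$ and $H$ below.

Here is the strategy. If the bound fails, there is a shortest witness $b$ in a saturated extension of $G$ whose length $\lambda$ is infinitely larger than that of the parameters. The group $\Gamma$ of elements of length $O(\lambda)$ acts transitively on a real tree, and the parameters lie in a point stabilizer $H$. A back-and-forth argument shows that, after fixing certain recurrent subtrees, the type of a tuple in $\Gamma$ depends only on the pattern of overlaps between translates of its convex hull. This allows us to replace $b$ with a witness in a subgroup $N$ which is an explicit amalgam over $H$. An automorphism of $N$ then shortens the witness, a contradiction. An induction on the formula lets us pass between these groups.

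The last step is a form of the shortening argument of Rips and Sela \cite{RS94}, and our generic lines play the role of the small cancellation words of Merzlyakov \cite{Mer66}. Theorem \ref{large} contains the elementary equivalence of non-abelian free groups, but we do not use \cite{Sel06,KM06,Sel10}. What we need about real trees is stated in paragraph \ref{trees}. We do not prove quantifier elimination, stability or decidability for the theories of these groups.

\section{Preliminaries}

\subsection{Model theory}
We refer to \cite{CK90}. We write $A\preceq B$ if $A$ is an elementary substructure of $B$. If $A\subset B\preceq C$ and $A\preceq C$, then $A\preceq B$. By the Keisler--Shelah theorem, elementarily equivalent structures have isomorphic ultrapowers. A $(2^{\aleph_0})^+$-saturated structure realizes every finitely satisfiable set of formulas that involves at most $2^{\aleph_0}$ variables and parameters. This is what \emph{saturation} refers to below.

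\subsection{Legal extensions}\label{legal}
The following notions come from \cite{And19}. Let $G$ be virtually free, and let $C$ be a finite subgroup with normalizer $M=N_G(C)$.

Suppose that $M$ is not virtually cyclic and normalizes no finite subgroup of $G$ strictly containing $C$. Then $G\ast_C(C\times\Z)$ is a \emph{legal large extension} of $G$.

Suppose instead that $G$ splits as an amalgam or HNN extension over $C$, and that $M$ is infinite virtually cyclic and not elliptic in this splitting. Let $K_G$ be the maximal order of a finite subgroup of $G$, and let $p=2K_G!$. Let $M'$ be an infinite virtually cyclic group whose finite subgroups have order at most $K_G$. In both $M$ and $M'$, the $p$-th powers form a normal subgroup of finite index. An embedding between these groups is \emph{nice} if it keeps non-conjugate finite subgroups non-conjugate and induces an injection between the quotients by the $p$-th powers. If there are nice embeddings $M\to M'$ and $M'\to M$, then $G\ast_MM'$ is a \emph{legal small extension} of $G$.

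A \emph{multiple legal extension} is the result of a finite, possibly empty, sequence of such extensions. It is again virtually free.

\begin{te}[{\cite[Theorem 1.17]{And19}}]\label{andre}
Two virtually free groups are $\forall\exists$-equivalent if and only if they have isomorphic multiple legal extensions.
\end{te}

\subsection{Real trees}\label{trees}
Let a group act by isometries on a real tree. An \emph{arc} is a non-degenerate segment, and its \emph{stabilizer} is its pointwise stabilizer. Two subsets \emph{overlap} if their intersection contains an arc. A \emph{finite tree} is the convex hull of a finite set. A \emph{germ} is a class of arcs with the same origin that share an initial subarc. It lies in a set if one of its representatives does.

\begin{de}
Let $D$ be a finite union of arcs and $F$ a finite symmetric subset of the group. An \emph{$F$-path} in $D$ is a sequence of germs in $D$, each being the image of the previous one by an element of $F$. We say that $D$ is \emph{$F$-recurrent} if, for every germ $\eta$ in $D$ and every arc $J\subset D$, some $F$-path in $D$ goes from $\eta$ to a germ in $J$. It is \emph{recurrent} if it is $F$-recurrent for some $F$.
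\end{de}

\begin{lemme}\label{hered}
Let $D$ be $F$-recurrent and let $I\subset D$ be an arc. Then $D$ is covered by finitely many $\langle F\rangle$-translates of $I$, and $I$ is $F'$-recurrent for some $F'\subset\langle F\rangle$.
\end{lemme}

\begin{proof}
Each point is the origin of finitely many germs in $D$, and each of these has a representative that some element of $\langle F\rangle$ sends into $I$. By compactness, $D$ is a finite union of arcs $D_i$ with $w_iD_i\subset I$ and $w_i\in\langle F\rangle$. We may assume $D_0=I$ and $w_0=1$. Let $F'=\{w_jfw_i^{-1}\mid f\in F\}$. Given an $F$-path in $D$ with both ends in $I$, apply a suitable $w_i$ to each term, using $w_0$ at the ends. This gives an $F'$-path in $I$ with the same ends.
\end{proof}

The next statement is Imanishi's theorem. It is stated in \cite{GLP94} for finite unions of intervals, and applies to a finite tree after cutting at the branch points.

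\begin{te}[{\cite[Theorem 3.1]{GLP94}}]\label{imanishi}
Let $D$ be a finite tree and $F$ a finite symmetric set of isometries. Then $D$ can be subdivided into finitely many edges of the following two kinds.
\begin{enumerate}
\item Edges of finite type. If $e$ is of finite type, $f\in F$ and $fe$ overlaps $D$, then $fe$ is an edge of finite type.
\item Edges grouped into minimal components. The union $U$ of the open edges of such a component is invariant under the pseudogroup generated by the restrictions of the $f\in F$ to the interiors of their domains, and every orbit in $U$ is dense in $U$.
\end{enumerate}
\end{te}

In the second case $\overline U$ is $F$-recurrent. Indeed, some $F$-path leads from any given germ in $\overline U$ to a germ with origin in $U$, since otherwise the points close to its origin would have finite orbits.

An action is of \emph{surface type} if the group is the fundamental group of a compact $2$-orbifold and the tree is dual to an arational measured foliation. When arc stabilizers are trivial, the non-trivial point stabilizers of such an action are the boundary and conical subgroups. The lift of a transversal is a recurrent arc, because the first return map is minimal.

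\begin{te}[{\cite[Theorem 5.1]{Gui08}}]\label{rips}
Let a finitely generated group act minimally and non-trivially on a real tree, with trivial arc stabilizers. Suppose that it has no non-trivial splitting over the trivial group relative to some finite family of elliptic subgroups. Then the tree is covered by an invariant family of pairwise non-overlapping subtrees. Each of them, under the action of its setwise stabilizer, is either a line with dense orbits or of surface type.
\end{te}

The simplicial vertex trees allowed in \cite{Gui08} do not occur here, since they would give a relative splitting over the trivial group.

\begin{te}[{\cite[Section 5]{RS94}, \cite[Section 4]{WR19}}]\label{mcg}
Consider an action of surface type with trivial arc stabilizers, and a point $y$ of the tree. There are automorphisms $\alpha_n$, induced by homeomorphisms of the orbifold, such that $d(y,\alpha_n(g)y)\to0$ for every element $g$.
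\end{te}

The reason is that transversals of measure tending to $0$ cut the orbifold into boundedly many foliated rectangles, so that infinitely many of these decompositions differ by homeomorphisms.

\section{Some subtrees of the asymptotic cone}\label{cone}

In this section and the next, $G$, $T$ and $o$ are as in Theorem \ref{bound}, and $K$ bounds the orders of the edge stabilizers. Consider the structure made of $G$, the vertex set of $T$ and $\Z$, with all relations and functions. Let $(\bG,\bT,\bZ)$ be a $(2^{\aleph_0})^+$-saturated elementary extension, and fix an infinite positive $\lambda\in\bZ$. We write $O(\lambda)$ for a quantity bounded by $n\lambda$ for some $n\in\mathbb N$, and $\mathrm{st}$ for the standard part. Set
\[\Gamma=\{g\in\bG\mid \|g\|=O(\lambda)\},\qquad |g|=\mathrm{st}(\|g\|/\lambda),\qquad H=\{g\in\Gamma\mid |g|=0\}.\]
The vertices of $\bT$ at distance $O(\lambda)$ from $o$ carry the pseudo-metric $\mathrm{st}(d/\lambda)$. The associated metric space is a real tree $X$. Since $T/G$ is finite, $\Gamma$ acts transitively on $X$, and the stabilizer of $o$ is $H\supset G$. From now on, translates and recurrence refer to this action. The centralizer of $C$ in $\Gamma$ is denoted by $Z(C)$.

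\subsection{Periodic lines}
Let $h\in\Gamma$ be hyperbolic on $\bT$, with translation length $\tau(h)$ such that $\tau(h)/\lambda$ is infinitesimal. Its axis defines a line in $X$, which we call a \emph{periodic line}. An arc is \emph{periodic} if it lies in a periodic line.

\begin{lemme}\label{periodic}
\begin{enumerate}
\item Two periodic lines that overlap are equal.
\item The stabilizer of a non-periodic arc fixes an edge of $\bT$ at distance $O(\lambda)$ from $o$. In particular it has order at most $K$.
\item If a line of $X$ is the axis of elements of $\Gamma$ with arbitrarily small positive translation lengths, then its arcs are periodic.
\item The setwise stabilizer $\pi$ of a periodic line has a subgroup $V\simeq\R$ acting simply transitively by translations, on which each element of $\pi$ acts by $v\mapsto v^{\pm1}$. Periodic arcs are recurrent.
\end{enumerate}
\end{lemme}

\begin{proof}
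(1) Suppose that the axes of $h,h'\in G$ share a segment longer than $K\tau(h)+\tau(h')$. We may assume that they translate it in the same direction. The elements $h^{-i}h'^{-1}h^ih'$, for $0\le i\le K$, fix its first edge, so two of them are equal. Thus $h'$ commutes with a non-trivial power of $h$, and the axes coincide. This statement transfers to $\bG$. Hence overlapping periodic lines come from the same axis in $\bT$.

(2) Let $p,q\in\bT$ represent the ends of the arc, and let $g$ fix the arc. If $g$ were hyperbolic on $\bT$, the formula $d(p,gp)=\tau(g)+2d(p,\mathrm{Axis}(g))$ and its analogue for $q$ would show that the arc is periodic. So $g$ is elliptic, $d(p,gp)=2d(p,\Fix(g))$, and likewise for $q$. Hence $g$ fixes a middle edge of $[p,q]$.

(3) Let $p,q$ represent the ends of an arc of the line. By saturation, some element that is hyperbolic on $\bT$ moves $p$ and $q$ by at most $\lambda/n$ for every $n$. Conclude with the same formula.

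(4) Let $h$ define the line. By the proof of (1), each $g\in\pi$ preserves the axis of $h$ in $\bT$. So $ghg^{-1}=ch^{\pm1}$, where $c$ lies in the pointwise stabilizer $C$ of this axis. For $n=K!$, the element $h^n$ centralizes $C$ and $(ch^{\pm1})^n\in Ch^{\pm n}$. Hence $w=h^{n^2}$ satisfies $gwg^{-1}=w^{\pm1}$. The elements $w^m\in\Gamma$, with $m\in\bZ$ divisible by all positive standard integers, form a $\mathbb Q$-vector space. By saturation, signed translation length in $X$ maps it onto $\R$. Let $V$ be the image of a linear section. Finally, two suitable elements of $V$ induce an irrational rotation on any given arc of the line, so this arc is recurrent.
\end{proof}

\subsection{Generic lines}
If $C\le G$ is finite, then $Z_G(C)$ has finitely many orbits of edges in $\Fix_T(C)$. Indeed, if $g^{-1}Cg$ and $g'^{-1}Cg'$ fix an edge $e$, and $g,g'$ induce the same embedding of $C$ in $G_e$, then $g'g^{-1}\in Z_G(C)$. So if $\Fix_T(C)$ is unbounded, $Z_G(C)$ contains a hyperbolic element. It then has a minimal subtree $T_C\subset\Fix_T(C)$, which has no leaves and is at finite Hausdorff distance from $\Fix_T(C)$.

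\begin{de}
A finite subgroup $C\le G$ is \emph{admissible} if $\Fix_T(C)$ is unbounded, $T_C$ is not a line, and the pointwise stabilizer of $T_C$ in $G$ is $C$. The $\Gamma$-conjugates of such a group are also called admissible.
\end{de}

\begin{lemme}\label{random}
Let $C\le G$ be admissible. For all large $n$, there is a segment $\Pi\subset T_C$ of length $n^6$ such that $\Pi\cap g\Pi$ has fewer than $n$ edges for every $g\in G\setminus C$.
\end{lemme}

\begin{proof}
Some finite subtree of $T_C$ has pointwise stabilizer $C$. By cocompactness, each half-tree of $T_C$ contains a $Z_G(C)$-translate of it, as well as a branch vertex. So a path whose stabilizer is larger than $C$ can be prolonged so that its stabilizer decreases. As there are finitely many orbits of edges, there is $\ell$ such that every oriented edge of $T_C$ can be continued, without backtracking, by two distinct paths of length $\ell$ with stabilizer $C$. Call them blocks. Starting from some edge, append $n^6$ blocks, each chosen at random among the two possibilities. Let $e_1,e_2,\dots$ be the edges of the resulting segment.

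Suppose that $g\notin C$ maps a subsegment of length $n\ge2\ell$ to another one. It cannot fix this subsegment, which contains a block. So, after possibly inverting $g$, there are $i<j$ and a sign such that $e_{j+s}=ge_{i\pm s}$ for $0\le s\le n/3$. Fix $i$, $j$ and the sign, and condition on the blocks up to the one containing $e_j$. At most $K$ elements send $e_i$ to $e_j$, and each of them determines the edges $e_{j+s}$ by induction on $s$. The probability of this event is thus at most $K2^{2-n/(3\ell)}$. There are at most $2(\ell n^6)^2$ choices of $i$, $j$ and the sign, so for large $n$ some segment avoids all these events. Truncate it to length $n^6$.
\end{proof}

\begin{lemme}\label{generic}
\begin{enumerate}
\item The stabilizer of a non-periodic arc is admissible.
\item If $C$ is admissible, then $Z(C)$ acts transitively on $\Fix_X(C)$.
\item There is a $\Gamma$-invariant family of pairwise non-overlapping lines in $X$ with the following properties. Each line is fixed pointwise by its setwise stabilizer, which is admissible. For each admissible $C\le H$, uncountably many orbits contain a line through $o$ with stabilizer $C$.
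\end{enumerate}
\end{lemme}

We fix such a family and call its members \emph{generic lines}. They contain no recurrent arc.

\begin{proof}
For a finite $C\le G$ and a vertex $p$, we have $2d(p,\Fix(C))=\max_{c\in C}d(p,cp)$. So $\Fix_X(C)$ is the image in $X$ of the fixed set of $C$ in $\bT$.

(1) Let $C$ be the stabilizer of a non-periodic arc $I$. By Lemma \ref{periodic}(2), after a translation $C$ fixes an edge of $T$, and so $C\le G$. As $I\subset\Fix_X(C)$, the tree $\Fix_T(C)$ is unbounded and $I$ lies in the image of the extension $\bT_C$ of $T_C$. If $T_C$ were a line, it would be the axis of an element of $G$ and $I$ would be periodic. The pointwise stabilizer of $T_C$ fixes $I$, so it is $C$.

(2) We may assume $C\le G$. Every vertex of $\bT$ fixed by $C$ is at finite distance from $Z_{\bG}(C)\cdot o$. Hence $\Fix_X(C)=Z(C)\cdot o$.

(3) Let $C\le G$ be admissible. Transfer Lemma \ref{random} with $n=\lfloor\sqrt\lambda\rfloor$ to get a segment $\Pi\subset\bT_C$. For each real $r\in(0,1)$, choose a vertex $v_r\in\Pi$ whose position, divided by $n^6$, has standard part $r$. Choose $z_r\in Z_{\bG}(C)$ with $z_rv_r$ at finite distance from $o$. Then $z_r\Pi$ defines a line $L_r\subset X$ fixed by $C$. Suppose that $g\in\Gamma$ and $gL_r$ overlaps $L_s$. Then $z_s^{-1}gz_r\in C$, so $z_sv_r=gz_rv_r$ is at distance $O(\lambda)$ from $z_sv_s$. This forces $r=s$ and $g\in C$.

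Take all the translates of the $L_r$, for one $C$ in each conjugacy class of admissible subgroups of $G$. Lines coming from different classes do not overlap, because the stabilizers of their arcs are not conjugate. The last assertion follows from (2).
\end{proof}

\subsection{Aperiodic pieces}
The following lemma is close in spirit to Reynolds's theorem on indecomposable trees \cite{Rey11}.

\begin{lemme}\label{cosets}
Let $I$ be an $F$-recurrent arc with no periodic subarc, and $\eta$ a germ in $I$. Then $\{g\in\Gamma\mid g\eta\text{ lies in }I\}$ meets finitely many cosets $\langle F\rangle g$.
\end{lemme}

\begin{proof}
Let $E$ be the finite set of endpoints of $I$ and of the arcs $I\cap f^{-1}I$, for $f\in F$. Any arc $\omega\subset I$ can be sent by an element of $\langle F\rangle$ to a subarc of $I$ that meets $E$. To see this, follow an $F$-path taking a germ at the midpoint of $\omega$ very close to an end of $I$. As long as the image of $\omega$ avoids $E$, the next image is contained in $I$, and the last image is not.

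Suppose that $g_1,\dots,g_m$ belong to the set in the statement and to distinct cosets, with $m>20K\cdot\#E$. Choose an arc $J\subset I$ with $g_iJ\subset I$ for all $i$. By Lemma \ref{periodic}(2), we may shrink $J$ so that all its subarcs have the same stabilizer $C$. Let $\omega\subset J$ be an oriented arc of length $\varepsilon$. Choose $p_i\in\langle F\rangle$ such that $p_ig_i\omega$ lies in $I$ and meets $E$. By the pigeonhole principle, $K+1$ of these arcs have the same orientation and midpoints within $\varepsilon/10$ of each other. They are not all equal, since the $p_ig_i$ are distinct and $\#C\le K$. So some $(p_jg_j)^{-1}p_ig_i$ is hyperbolic on $X$, with axis containing $\omega$ and translation length at most $\varepsilon/10$. It maps a subarc of $J$ into $J$, so it normalizes $C$.

Apply this to arcs $J=\omega_0\supset\omega_1\supset\cdots$, each half as long as the previous one, to get elements $\gamma_n$. The commutator of $\gamma_n$ and $\gamma_{n+1}$ fixes a subarc of $\omega_{n+1}$, so it lies in $C$. As $\gamma_n$ normalizes $C$, its axis is fixed by $C$. Hence $\gamma_{n+1}\gamma_n\gamma_{n+1}^{-1}$ and $\gamma_n$ have the same axis, and so do $\gamma_{n+1}$ and $\gamma_n$. By Lemma \ref{periodic}(3), $J$ is periodic. This is a contradiction.
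\end{proof}

For an arc $J$, let $\pi(J)$ be the group generated by the $g\in\Gamma$ such that $gJ$ overlaps $J$.

\begin{de}
An \emph{aperiodic piece} is a subtree $Y\subset X$ that contains a recurrent arc and no periodic arc, and satisfies the following for every arc $J\subset Y$: the setwise stabilizer of $Y$ is $\pi(J)$, and every arc of $Y$ is covered by finitely many $\pi(J)$-translates of $J$.
\end{de}

Since $Y=\pi(J)\cdot J$, two aperiodic pieces that overlap are equal.

\begin{lemme}\label{exist}
A recurrent arc $I$ with no periodic subarc has a subarc in an aperiodic piece.
\end{lemme}

\begin{proof}
Apply Theorem \ref{imanishi} to $I$ and a set $F$ for which it is recurrent. There is no edge of finite type, so we can choose an arc $I_0$ in an open edge of a minimal component. Let $J\subset I_0$ be an arc. Each point of $I_0$ has an open neighbourhood in $I$ contained in a translate of $J$. So $I_0$ is covered by translates $g_1J=J,g_2J,\dots,g_nJ$ that are connected through overlaps, and therefore all $g_i$ lie in $\pi(J)$. If $gI_0$ overlaps $I_0$, then some $gg_iJ$ overlaps some $g_jJ$, so $g\in\pi(J)$. Thus $\pi(J)=\pi(I_0)$. Call this group $\pi$.

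The set $Y=\pi I_0$ is a subtree, and each of its arcs is covered by finitely many $\pi$-translates of $I_0$, hence of $J$. It follows that $Y$ has no periodic arc, and that $gY$ overlaps $Y$ only if $g\in\pi$. Every arc of $Y$ contains a $\pi$-translate of a subarc of $I_0$. So $Y$ is an aperiodic piece.
\end{proof}

\begin{prop}\label{dichotomy}
Let $Y$ be an aperiodic piece with setwise stabilizer $\pi$. Then $\pi$ is finitely generated, and all arcs of $Y$ have the same stabilizer $C$, which is admissible and normal in $\pi$. Moreover, the action of $\bar\pi=\pi/C$ on $Y$ satisfies one of the following.
\begin{enumerate}
\item $\bar\pi=\bar\pi_{y_1}\ast\dots\ast\bar\pi_{y_r}\ast\F$, where $\F$ is free and the $y_i$ represent the orbits of points with non-trivial stabilizer.
\item It is of surface type.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an $F$-recurrent arc $I\subset Y$ all of whose subarcs have the same stabilizer $C$. Discarding useless elements, we have $F\subset\pi$. The generators of $\pi=\pi(I)$ normalize $C$. So $C$ fixes $Y$ and is the stabilizer of each of its arcs. It is admissible by Lemma \ref{generic}. Fix a germ $\eta$ in $I$, and representatives $g_1,\dots,g_m\in\pi$ of the cosets in Lemma \ref{cosets}. If $gI$ overlaps $I$, some $p\in\langle F\rangle$ sends $\eta$ into $I\cap g^{-1}I$, and then $gp\in\langle F\rangle g_i$ for some $i$. Hence $F$ and the $g_i$ generate $\pi$.

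For a finite family $\mathcal H$ of point stabilizers, consider the Grushko decomposition $\bar\pi=\bar\pi_1\ast\dots\ast\bar\pi_r\ast\F_s$ relative to $\mathcal H$. Choose $\mathcal H$ so that $r+2s$ is minimal. Then every point stabilizer is conjugate into some $\bar\pi_i$, or is trivial. Otherwise, adding it to $\mathcal H$ would give a decomposition having a proper refinement relative to $\mathcal H$, and a proper refinement increases $r+2s$. If all the $\bar\pi_i$ are elliptic, then (1) holds by malnormality of free factors.

Suppose that $\bar\pi_1$ is not elliptic, and apply Theorem \ref{rips} to its minimal subtree. Lines with dense orbits are excluded by Lemma \ref{periodic}(3). So there is a subtree $Y_0$ of surface type. Let $\Lambda\le\pi$ be the preimage of its stabilizer in $\bar\pi_1$. Some arc $J\subset Y_0$ is $F_0$-recurrent with $F_0\subset\Lambda$. Suppose that $gJ$ overlaps $J$. Infinitely many $p\in\Lambda$ send a fixed germ of $J$ into $J\cap g^{-1}J$. By Lemma \ref{cosets}, infinitely many of the $gp$ lie in a single coset $\Lambda g'$. Thus $g\Lambda g^{-1}\cap\Lambda$ is infinite, and the image of $g$ lies in $\bar\pi_1$ by malnormality. As these elements generate $\pi$, we get $\bar\pi=\bar\pi_1$. They then preserve $Y_0$, because distinct $\bar\pi_1$-translates of $Y_0$ do not overlap. Hence $Y=\pi J=Y_0$, and (2) holds.
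\end{proof}

\section{Isometries of convex subgroups are elementary}

\subsection{Preliminary lemmas}
A product $g_1g_2$ in $\Gamma$ is \emph{geodesic} if $|g_1g_2|=|g_1|+|g_2|$. A set $S\subset\Gamma$ is \emph{hereditary} if $H\subset S=S^{-1}$ and $S$ contains both factors of every geodesic product that belongs to $S$. In that case $HSH=S$, and we call $[go,g'o]$ an \emph{$S$-segment} if $g^{-1}g'\in S$. Translates and subsegments of $S$-segments are $S$-segments.

A hereditary subgroup $A$ is called \emph{convex}. Its orbit $Ao$ is a subtree, and if $gAo$ meets $Ao$ then $g\in A$, because $H\subset A$. A homomorphism $\rho$ from $A$ to $\Gamma$ is \emph{$1$-Lipschitz} if $|\rho(g)|\le|g|$ for all $g$.

\begin{lemme}\label{glue}
Let $S$ be hereditary.
\begin{enumerate}
\item $\langle S\rangle$ is convex, and the $\langle S\rangle$-segments are the finite concatenations of $S$-segments.
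\item Let $\phi$ be a map from $S$ to a group $Q$ such that $\phi(s^{-1})=\phi(s)^{-1}$, and $\phi(s_1s_2)=\phi(s_1)\phi(s_2)$ for every geodesic product $s_1s_2\in S$. Then $\phi$ extends to a homomorphism on $\langle S\rangle$. If $Q=\Gamma$ and $\phi$ preserves $|\cdot|$, the extension is $1$-Lipschitz.
\end{enumerate}
\end{lemme}

\begin{proof}
If $g\in\langle S\rangle$, then $[o,go]$ is covered by finitely many $S$-segments. This gives (1). For $g,g'\in\langle S\rangle$, choose a chain $g=g_0,\dots,g_n=g'$ with $g_{i-1}^{-1}g_i\in S$ and with the points $g_io$ in this order along $[go,g'o]$, repetitions being allowed. Set $\chi(g,g')=\prod_i\phi(g_{i-1}^{-1}g_i)$. Inserting a term does not change this product, and two chains have a common refinement. So $\chi$ is well defined. It is invariant under left translation, multiplicative along geodesics, and $\chi(g',g)=\chi(g,g')^{-1}$. Passing through the centre of a tripod gives $\chi(g,g')\chi(g',g'')=\chi(g,g'')$ in general. Hence $g\mapsto\chi(1,g)$ is the required homomorphism, and the last assertion is the triangle inequality.
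\end{proof}

For a subtree $Y$ containing $o$, set $\widetilde Y=\{g\in\Gamma\mid go\in Y\}$. If $A$ is convex, the set $A\cup\widetilde Y^{-1}\widetilde Y$ is hereditary. So $A[Y]=\langle A,\widetilde Y\rangle$ is convex.

\begin{lemme}\label{presentation}
Let $A$ be convex, and let $(Y_j)$ be non-degenerate subtrees containing $o$, with setwise stabilizers $\pi_j$. Suppose that no arc of $Y_j$ is an $A$-segment, and that $gY_j$ overlaps $Y_k$ only if $j=k$ and $g\in\pi_j$. Let $\phi:A\to Q$ be a homomorphism, and let $u_j:\widetilde Y_j\to Q$ be maps that agree with $\phi$ on $H$ and satisfy
\[u_j(pgh)=u_j(p)u_j(g)\phi(h)\qquad(p\in\pi_j,\ g\in\widetilde Y_j,\ h\in H).\]
Then $\phi$ and the $u_j$ extend to a homomorphism on the group generated by $A$ and the $\widetilde Y_j$.
\end{lemme}

\begin{proof}
For $g,g'\in\widetilde Y_j$, set $\phi(g^{-1}g')=u_j(g)^{-1}u_j(g')$. If $g^{-1}g'\in H$, this is the given value. Otherwise $g^{-1}g'\notin A$, and any other expression $g_1^{-1}g_1'$ with $g_1,g_1'\in\widetilde Y_k$ has $k=j$ and $(g_1,g_1')=(pg,pg')$ with $p\in\pi_j$. So $\phi$ is well defined. A geodesic factorization of $g^{-1}g'$ has the form $(g^{-1}g'')(g''^{-1}g')$ with $g''\in\widetilde Y_j$, so Lemma \ref{glue} applies.
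\end{proof}

\subsection{Extending isometries}
Let $R$ be the group generated by $H$ and the elements $g$ such that $[o,go]$ is a recurrent arc. Let $N$ be the group generated by $R$ and the elements $g$ such that $[o,go]$ lies in a generic line. Both are convex, by Lemmas \ref{hered} and \ref{glue}.

\begin{de}
An \emph{$R$-isometry} is a homomorphism $f:R[D]\to\Gamma$, where $D$ is a finite tree containing $o$, such that $f$ is the identity on $R$ and $|f(g)|=|g|$ for all $g$.
\end{de}

Such a map is injective, since its kernel lies in $H$. The map $go\mapsto f(g)o$ sends $D$ isometrically onto a finite tree $D'$. We have $f(R[D])=R[D']$, and $f^{-1}$ is an $R$-isometry.

We want to extend $f$ to a larger tree. The next lemma does this while respecting finitely many constraints, and saturation will do the rest.

\begin{lemme}\label{approx}
Let $f:A=R[D]\to\Gamma$ be an $R$-isometry and let $Y\supset D$ be a finite tree. Let $E\subset Y$ and $F\subset\Gamma$ be finite sets. There are a convex group $B\subset\langle f(A),N\rangle$, a $1$-Lipschitz homomorphism $\rho:B\to\Gamma$ that is the identity on $H$, and a map $\sigma:\widetilde Y\to B$ with $\sigma(1)=1$, such that $\chi(g,g')=\sigma(g)^{-1}\sigma(g')$ has the following properties.
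\begin{enumerate}
\item $\rho(\chi(g,g'))=g^{-1}g'$ and $|\chi(g,g')|=|g^{-1}g'|$, and $\chi(g,gh)=h$ for $h\in H$.
\item $\chi(g,g')=f(g^{-1}g')$ whenever $go,g'o\in E$ and $g^{-1}g'\in A$.
\item $\chi(\gamma g,\gamma g')=\chi(g,g')$ whenever $\gamma\in F$ and $g,g',\gamma g,\gamma g'\in\widetilde Y$.
\end{enumerate}
\end{lemme}

\begin{proof}
We may assume $F$ symmetric. Subdivide $Y$ by Theorem \ref{imanishi}. Make the points of $E$ vertices, together with the finite orbits of those lying in edges of finite type. Then cut every edge of finite type at its midpoint. Call an edge a \emph{letter} if it is not an $A$-segment. Edges in minimal components are recurrent by Lemma \ref{hered}, so letters are of finite type. Hence, if $e$ is a letter and $\gamma\in F$, either $\gamma e$ is a letter or it does not overlap $Y$. Consider the equivalence relation on letters generated by $e\sim\gamma e$. Because we cut at the midpoints, a sequence of elements of $F$ that brings a letter back to itself through letters fixes it pointwise.

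For each class $j$, translate one of its letters to an arc $Y_j$ with origin $o$. This arc is not periodic, so its stabilizer $C_j\le H$ is admissible. By the previous paragraph, we can write the letters of the class as $e=w_eY_j$, in such a way that $w_{\gamma e}\in\gamma w_eC_j$ whenever $\gamma\in F$ and $\gamma e$ is a letter.

Write $f(A)=R[D']$. Generic lines do not overlap each other, so only countably many of them overlap $D'$. Choose generic lines $L_j$ through $o$ with stabilizers $C_j$, in distinct orbits, and with no translate overlapping $D'$. No arc of $L_j$ is an $f(A)$-segment. Let $Y_j'\subset L_j$ be an arc with origin $o$ and the same length as $Y_j$. By Lemma \ref{generic}(2), there are $t_{j,r},t'_{j,r}\in Z(C_j)$ sending $o$ to the points of $Y_j$ and $Y_j'$ at distance $r$ from $o$. We take $t_{j,0}=t'_{j,0}=1$.

Let $B$ be generated by $f(A)$ and the $t'_{j,r}$. By Lemma \ref{presentation}, $f^{-1}$ extends to a homomorphism $\rho:B\to\Gamma$ with $\rho(t'_{j,r})=t_{j,r}$. It is $1$-Lipschitz by Lemma \ref{glue}.

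We first define $\chi(g,g')$ when $go$ and $g'o$ lie in a common edge $e$. If $e$ is an $A$-segment, set $\chi(g,g')=f(g^{-1}g')$. If $e$ is a letter of class $j$, write $g=w_et_{j,r}h$ and $g'=w_et_{j,r'}h'$ with $h,h'\in H$, and set
\[\chi(g,g')=(t'_{j,r}h)^{-1}(t'_{j,r'}h').\]
This does not change if $w_e$ is multiplied on the right by an element of $C_j$, because $C_j$ commutes with the $t_{j,r}$ and the $t'_{j,r}$. Over each edge, $\chi$ satisfies (1) and the identity $\chi(g,g')\chi(g',g'')=\chi(g,g'')$. In particular the definitions agree over the vertices. As $Y$ is a tree, $\chi$ extends uniquely to $\widetilde Y\times\widetilde Y$ with the same identity. Set $\sigma(g)=\chi(1,g)$.

We have $\rho(\chi(g,g'))=g^{-1}g'$ and, by the triangle inequality, $|\chi(g,g')|\le|g^{-1}g'|$. Equality holds because $\rho$ is $1$-Lipschitz. This proves (1). In (2), the segment $[go,g'o]$ is a union of edges, all of which are $A$-segments. For (3), subdividing $[go,g'o]$, we may assume that it is an arc in an edge $e$ and that its image by $\gamma$ lies in an edge $e'$. If one of these edges is a letter, then $e'=\gamma e$ and we use $w_{\gamma e}\in\gamma w_eC_j$. Otherwise both sides equal $f(g^{-1}g')$.
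\end{proof}

\begin{prop}\label{extension}
Let $f:A=R[D]\to\Gamma$ be an $R$-isometry and let $b\in\Gamma$. Then $f$ extends to an $R$-isometry $\hat f$ defined at $b$. Moreover, let $\psi(y)$ be a formula with parameters that holds in $\bG$ for all elements of $\langle f(A),N\rangle$. Then $\hat f$ can be chosen so that $\bG\models\psi(\hat f(b))$.
\end{prop}

\begin{proof}
We may assume $b\notin A$. Let $Y=D\cup[o,bo]$. For $x\in Y$, choose $g_x\in\Gamma$ with $g_xo=x$, taking $g_o=1$ and $g_{bo}=b$. Set $s_{xy}=g_x^{-1}g_y$. For each $q=(x,y,u,v)\in Y^4$ with $s_{xy}\notin R$, set
\[H_q=\{h\in H\mid s_{uv}^{-1}hs_{xy}\in H\}.\]
For $h\in H_q$, the element $g_uhg_x^{-1}$ sends $x$ to $u$ and $y$ to $v$. The arc $[x,y]$ is not periodic, so $H_q$ is finite. By saturation, there is a rational $0<\delta_q<d(x,y)/2$ such that every $h\in\Gamma$ with $|h|\le\delta_q$ and $|s_{uv}^{-1}hs_{xy}|\le\delta_q$ belongs to $H_q$.

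We look for elements $g'_x\in\bG$, for $x\in Y$, such that with $s'_{xy}=g_x'^{-1}g'_y$:
\begin{enumerate}
\item[(a)] $g'_o=1$, and $s'_{xy}\in\Gamma$ with $|s'_{xy}|=d(x,y)$;
\item[(b)] $s'_{xy}=f(s_{xy})$ whenever $s_{xy}\in A$;
\item[(c)] $s_{uv}'^{-1}hs'_{xy}=s_{uv}^{-1}hs_{xy}$ for all $q$ and all $h\in H_q$;
\item[(d)] for all $q$, every $h\in\bG$ with $\|h\|\le\delta_q\lambda$ and $\|s_{uv}'^{-1}hs'_{xy}\|\le\delta_q\lambda$ lies in $H_q$;
\item[(e)] $\bG\models\psi(g'_{bo})$.
\end{enumerate}
These conditions are expressed by at most $2^{\aleph_0}$ formulas, using rational approximations in (a).

\smallskip
\emph{Step 1: the conditions are finitely satisfiable.} Take finitely many of them. Let $E$ be the set of points involved, and $F$ the set of the $g_uhg_x^{-1}$ with $h\in H_q$, for the quadruples $q$ involved. Apply Lemma \ref{approx} and set $g'_x=\sigma(g_x)$. Conditions (a), (b) and (e) are clear. For (c), let $\gamma=g_uhg_x^{-1}$ and $k=s_{uv}^{-1}hs_{xy}\in H$. Then $\gamma g_x=g_uh$ and $\gamma g_y=g_vk$, so $s'_{xy}=\chi(g_uh,g_vk)=h^{-1}s'_{uv}k$.

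Let $h$ be as in (d), and let $I=[o,s'_{xy}o]\subset Bo$. The ends of $hI$ are within $\delta_q$ of the ends of $[o,s'_{uv}o]\subset Bo$, and $I$ is longer than $2\delta_q$. So $hI$ meets $Bo$, and $h\in B$. Since $\rho$ is $1$-Lipschitz and sends each $s'$ to the corresponding $s$, the element $h_0=\rho(h)$ lies in $H_q$ by the choice of $\delta_q$. By (c), $h_0I=[o,s'_{uv}o]$. Hence $n=h_0^{-1}h\in\ker\rho$ moves the ends of $I$ by at most $\delta_q$, and there is a point $p\in I$ with $np\in I$. The map $go\mapsto\rho(g)o$ is $1$-Lipschitz on $Bo$ and preserves the distance between the ends of $I$, so it is injective on $I$. It identifies $p$ and $np$, so $np=p$. Thus $n$ is conjugate in $B$ to an element of $H\cap\ker\rho=\{1\}$. This gives $h=h_0\in H_q$.

\smallskip
\emph{Step 2: construction of $\hat f$.} By saturation, some family $(g'_x)$ satisfies all the conditions. The map $\iota:x\mapsto g'_xo$ is an isometry from $Y$ onto a finite tree. For $h,k\in H$ and all $x,y,u,v\in Y$, we have
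\begin{equation}\label{same}
hs_{xy}k=s_{uv}\iff hs'_{xy}k=s'_{uv}.
\end{equation}
This follows from (c) and (d) if $s_{xy}\notin R$, by symmetry if $s_{uv}\notin R$, and from (b) if both lie in $R$.

We claim that $s_{xy}\in R$ if and only if $s'_{xy}\in R$. One direction is (b). For the other, suppose that an element of $\Gamma$ sends $\iota(x),\iota(y)$ to $\iota(u),\iota(v)$. It has the form $g'_uhg_x'^{-1}$ with $h\in H$ and $hs'_{xy}\in s'_{uv}H$. By \eqref{same}, $g_uhg_x^{-1}$ sends $x,y$ to $u,v$. Hence an arc $J\subset Y$ is recurrent whenever $\iota(J)$ is, and the claim follows from Lemma \ref{glue}(1).

Let $S=R\cup\bigcup Hs_{xy}H$ and $S'=R\cup\bigcup Hs'_{xy}H$. These sets are hereditary. By \eqref{same}, (b) and the claim, there is a length-preserving bijection $\phi:S\to S'$ that is the identity on $R$ and sends $hs_{xy}k$ to $hs'_{xy}k$. The geodesic factorizations of $hs_{xy}k$ are the $(hs_{xz}m)(m^{-1}s_{zy}k)$ with $z\in[x,y]$ and $m\in H$, and likewise in $S'$. By Lemma \ref{glue}, $\phi$ and $\phi^{-1}$ extend to mutually inverse $1$-Lipschitz homomorphisms. The first one is an $R$-isometry $\hat f$ defined on $R[Y]$. It sends $g_x$ to $g'_x$, so it extends $f$ by (b), and (e) gives the last assertion.
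\end{proof}

\begin{co}\label{elementary}
If $f$ is an $R$-isometry and $\bar a$ is a tuple in its domain, then $\bar a$ and $f(\bar a)$ satisfy the same formulas in the group $\Gamma$.
\end{co}

\begin{proof}
The $R$-isometries are isomorphisms between subgroups of $\Gamma$. Their family is closed under inversion, so by Proposition \ref{extension} it is a back-and-forth system.
\end{proof}

\begin{co}\label{density}
Let $\varphi(\bar x,y)$ be a formula of the language of groups that has the same truth value in $\Gamma$ and in $\bG$ on every tuple of $\Gamma$. Suppose that $\bG\models\varphi(\bar a,b)$, with $\bar a$ in $N$ and $b\in\Gamma$. Then $\bG\models\varphi(\bar a,b')$ for some $b'\in N$.
\end{co}

\begin{proof}
Let $D$ be the convex hull of $o$ and the $a_io$. Then $\bar a$ lies in $R[D]\subset N$. If there is no such $b'$, apply Proposition \ref{extension} to the identity of $R[D]$ and to $\psi(y)=\neg\varphi(\bar a,y)$. We get an $R$-isometry $\hat f$ fixing $\bar a$ such that $\varphi(\bar a,\hat f(b))$ fails in $\bG$, hence in $\Gamma$. But $\varphi(\bar a,b)$ holds in $\Gamma$, which contradicts Corollary \ref{elementary}.
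\end{proof}

\subsection{Automorphisms of $N$}

\begin{prop}\label{shorten}
\begin{enumerate}
\item For every $b\in N$, there is an automorphism $\theta$ of $N$ that fixes $H$ pointwise and satisfies $|\theta(b)|<1$.
\item For every admissible $C\le H$, there is an isomorphism $N\ast_C(C\times\Z)\to N$ that is the identity on $H$.
\end{enumerate}
\end{prop}

\begin{proof}
Call \emph{piece} a periodic line, a generic line or an aperiodic piece. Distinct pieces do not overlap. By Lemmas \ref{hered} and \ref{exist}, a recurrent arc is covered by finitely many translates of an arc in a piece. So the $N$-segments are exactly the finite concatenations of segments contained in pieces. Choose a piece $Y$ through $o$ in each orbit. The group $H[Y]$ does not depend on this choice. By Lemma \ref{presentation} with $A=H$, the group $N$ is the free product of the groups $H[Y]$ amalgamated over $H$.

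Let $\pi$ be the setwise stabilizer of $Y$, and let $\Omega\ni o$ be a set of representatives for the $\pi$-orbits in $Y$. Choose $z_y\in\Gamma$ with $z_yo=y$ for $y\in\Omega$, and $z_o=1$. The set $\widetilde Y$ is the disjoint union of the double cosets $\pi z_yH$. So Lemma \ref{presentation} shows that $H[Y]$ is the quotient of $H\ast\pi\ast\F(z_y\mid y\in\Omega\setminus\{o\})$ by the relations
\begin{equation}\label{relations}
z_y^{-1}pz_y=h_{y,p}\qquad(y\in\Omega,\ p\in\pi_y),
\end{equation}
where $h_{y,p}\in H$ is the value of the left-hand side in $\Gamma$.

We claim that $H[Y]$ is obtained from a subgroup $P_Y\supset H$ by adding stable letters, each subject only to commuting with an admissible subgroup of $H$. We also claim that $P_Y$ has automorphisms $\theta_n$ fixing $H$ pointwise such that $|\theta_n(g)|\to0$ for all $g\in P_Y$. It suffices to check this limit on generators.

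\emph{Periodic lines.} Here $\Omega=\{o\}$, and we take $P_Y=H[Y]=H\ast_{\pi_o}\pi$. By Lemma \ref{periodic}(4), $\pi=V\rtimes\pi_o$, and $\pi_o$ acts on $V\simeq\R$ by $\pm1$. Let $\theta_n$ be the identity on $H$ and division by $n$ on $V$.

\emph{Generic lines.} Here $\pi=C$ is admissible and $\Omega=Y$. Choose $z_y\in Z(C)$. We take $P_Y=H$, and the stable letters are the $z_y$ for $y\ne o$. They have arbitrarily small lengths.

\emph{Aperiodic pieces.} Let $C$ be as in Proposition \ref{dichotomy}. The group $\pi$ is countable, and an element of $\pi\setminus C$ fixes at most one point of $Y$. So, after translating $Y$, we have $\pi_o=C$. Choose $z_y\in Z(C)$. If $y\ne o$ and $\pi_y=C$, then \eqref{relations} only says that $z_y$ commutes with $C$, so $z_y$ is a stable letter. Let $P$ be the group generated by $H$, $\pi$ and the finitely many $z_y$ with $\pi_y\ne C$.

In case (1) of Proposition \ref{dichotomy}, we take the $y_i$ in $\Omega$. The group $\pi$ is the amalgam over $C$ of the groups $\pi_{y_i}$ and of groups $C\rtimes\langle p_j\rangle$. Use \eqref{relations} to eliminate $\pi_{y_i}$ from the presentation. The only remaining relation says that $z_{y_i}$ commutes with $C$. Next write $p_j=q_jh_j$ with $q_j\in Z(C)$ and $h_j\in H$, which is possible by Lemma \ref{generic}(2). As $h_j$ acts on $C$ in the same way as $p_j$, the relations involving $p_j$ say exactly that $q_j$ commutes with $C$. So the $z_{y_i}$ and the $q_j$ are further stable letters, and we take $P_Y=H$.

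In case (2), we take $P_Y=P$. There are finitely many equivalence classes of extensions of the finitely presented group $\bar\pi$ by $C$. The groups $\pi_y$ fall into finitely many conjugacy classes and are finite or virtually cyclic, so they have finite outer automorphism groups. Therefore, among the automorphisms of $\bar\pi$ induced by homeomorphisms, a subgroup of finite index consists of automorphisms having a lift to $\pi$ that is the identity on $C$ and a conjugation on each $\pi_y$. Infinitely many terms of the sequence of Theorem \ref{mcg}, taken at the point $o$, lie in one right coset of this subgroup. Precomposing them with the inverse of one of them, we get such lifts $\alpha_n$ with $|\alpha_n(p)|\to0$ for all $p\in\pi$. For $y\in\Omega$ with $\pi_y\ne C$, let $p_{n,y}\in\pi$ be such that $\alpha_n$ is conjugation by $p_{n,y}$ on $\pi_y$. Define $\theta_n$ as the identity on $H$, as $\alpha_n$ on $\pi$, and by $z_y\mapsto p_{n,y}z_y$. It respects \eqref{relations}, and $\alpha_n^{-1}$ provides its inverse. If $p\in\pi_y\setminus C$, then $p_{n,y}y$ is the only fixed point of $\alpha_n(p)$ in $Y$, so $|\theta_n(z_y)|=|\alpha_n(p)|/2\to0$. This proves the claims.

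Thus $N$ is obtained from the amalgam of the $P_Y$ over $H$ by adding stable letters $t$, each commuting with an admissible group $C_t\le H$. By Lemma \ref{generic}(3), we can arrange that a given admissible $C\le H$ equals $C_t$ for infinitely many $t$. This proves (2).

For (1), write $b$ as a word in elements of finitely many $P_Y$ and in finitely many stable letters $t$. For each such $t$, choose a generic line through $o$ with stabilizer $C_t$, in a new orbit not involved in the word, and use it as the representative of its orbit. Exchange $t$ with a stable letter of length $1/n$ coming from that line, fix the other stable letters, and apply $\theta_n$ on each $P_Y$. This defines automorphisms of $N$ fixing $H$ pointwise, and the lengths of the images of $b$ tend to $0$.
\end{proof}

\section{Proofs of the main results}

\subsection{Bounded witnesses}
We keep the notation of Section \ref{cone}, but now let $\lambda$ vary and write $\Gamma_\lambda$, $H_\lambda$, $N_\lambda$. Theorem \ref{bound} is the first half of the following statement.

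\begin{te}\label{induction}
Every formula satisfies the bound of Theorem \ref{bound}. For every infinite $\lambda$, the groups $N_\lambda$ and $\Gamma_\lambda$ are elementary subgroups of $\bG$.
\end{te}

\begin{proof}
Call a formula of the language of groups \emph{absolute} if, for every infinite $\lambda$, it has the same truth value in $\Gamma_\lambda$ and $\bG$ on tuples of $\Gamma_\lambda$, and the same truth value in $N_\lambda$ and $\bG$ on tuples of $N_\lambda$. Quantifier-free formulas are absolute, and so are Boolean combinations of absolute formulas. Let $\varphi(\bar x,y)$ be absolute, where $y$ is a single variable. We show that $\varphi$ satisfies the bound and that $\exists y\,\varphi$ is absolute.

Suppose that the bound fails. By saturation, there are $\bar a,b$ in $\bG$ such that $\bG\models\varphi(\bar a,b)$, the length $\|b\|$ is minimal for this property, and $\|b\|>n(1+\|\bar a\|)$ for all $n\in\mathbb N$. Take $\lambda=\|b\|$. Then $\bar a$ lies in $H_\lambda$ and $b\in\Gamma_\lambda$. By Corollary \ref{density}, there is $b'\in N_\lambda$ such that $\varphi(\bar a,b')$ holds in $\bG$, hence in $N_\lambda$. By Proposition \ref{shorten}(1), some automorphism $\theta$ of $N_\lambda$ fixes $\bar a$ and satisfies $|\theta(b')|<1$. Then $\varphi(\bar a,\theta(b'))$ holds in $N_\lambda$, hence in $\bG$. But $\|\theta(b')\|<\lambda=\|b\|$, a contradiction. So the bound holds in $G$, and it transfers to $\bG$.

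Now let $\lambda$ be any infinite element, let $\bar a$ lie in $\Gamma_\lambda$, and suppose that $\bG\models\exists y\,\varphi(\bar a,y)$. The bound gives a witness in $\Gamma_\lambda$. If $\bar a$ lies in $N_\lambda$, Corollary \ref{density} then gives a witness in $N_\lambda$. As $\varphi$ is absolute, it follows that $\exists y\,\varphi$ is absolute.

By induction, all formulas are absolute and satisfy the bound for a single variable $y$. For a tuple $\bar y$, choose the coordinates one at a time.
\end{proof}

\subsection{Elementary embeddings}

\begin{proof}[Proof of Theorem \ref{graphs}]
Let $G=\pi_1(\Delta)$ act on its Bass--Serre tree $T$, and let $\U$ be an ultrafilter. Let $G_0\le G^\U$ be the group of elements with $\|g\|$ finite. By Theorem \ref{bound} and the Tarski--Vaught test, $G_0\preceq G^\U$, and hence $G\preceq G_0$. The group $G_0$ acts on the connected component of $o$ in the graph $T^\U$, which is a tree. The quotient graph is still $T/G$. The vertices and edges of $T$ have stabilizers $G_v^\U$ and $G_e^\U=G_e$ respectively. So $G_0=\pi_1(\Delta^\U)$, where $\Delta^\U$ is obtained by replacing each vertex group with its ultrapower. We have shown that $\pi_1(\Delta)\preceq\pi_1(\Delta^\U)$, and the same holds for $\Delta'$.

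Apply the Keisler--Shelah theorem to the many-sorted structures $(G_v)_v$ and $(G'_v)_v$, with constants for all elements of the $G_v$. We get $\U$ and isomorphisms $G_v^\U\simeq(G'_v)^\U$ that fix $G_v$. They induce an isomorphism $\pi_1(\Delta^\U)\simeq\pi_1(\Delta'^{\,\U})$ that fixes $\pi_1(\Delta)$. So $\pi_1(\Delta)\subset\pi_1(\Delta')$ are both elementary in this group, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $G\ast_C(C\times\Z)$ be a legal large extension. Let $G$ act cocompactly on a tree $T$ with finite vertex stabilizers. The group $Z_G(C)$ has finite index in $N_G(C)$, so it is not virtually cyclic. Thus $\Fix_T(C)$ is unbounded and $T_C$ is not a line. The pointwise stabilizer of $T_C$ is finite, contains $C$ and is normalized by $N_G(C)$, so it equals $C$. Hence $C$ is admissible.

Fix an infinite $\lambda$ and let $N=N_\lambda$. By Theorem \ref{induction}, $G\preceq N$. By Theorem \ref{graphs},
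\[G\ast_C(C\times\Z)\preceq N\ast_C(C\times\Z).\]
By Proposition \ref{shorten}(2), the right-hand side is isomorphic to $N$ by a map fixing $G$. So $G$ is elementary in it, and therefore in $G\ast_C(C\times\Z)$.
\end{proof}

\subsection{Elementary equivalence}

\begin{prop}\label{small}
A virtually free group $G$ is elementarily equivalent to each of its legal small extensions $G'=G\ast_MM'$.
\end{prop}

\begin{proof}
We use the notation of paragraph \ref{legal} and view $M$ as a subgroup of $M'$. In the Bass--Serre tree of the splitting over $C$, the group $M$ has an axis $L$, whose edges all have stabilizer $C$. If $gL$ shares an edge with $L$, then $g$ normalizes $C$, so $g\in M$. Hence the incidence graph between the vertices of the tree and the translates of $L$ is a tree (compare with the tree of cylinders \cite{GL11}). It gives a splitting $\Delta$ of $G$ with finite edge groups, in which $M$ is a vertex group. There are two cases.
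\begin{itemize}
\item $M=C\rtimes\langle z\rangle$, and there is one incident edge, with group $C$.
\item $M=A_1\ast_CA_2$ with $[A_i:C]=2$, and there are two incident edges, with groups $A_1$ and $A_2$. In this case set $z=a_2a_1$, with $a_i\in A_i\setminus C$.
\end{itemize}
Replacing $M$ with $M'$ in $\Delta$ gives a splitting $\Delta'$ of $G'$.

The groups $M$ and $M'$ embed in each other. So $C$ is also the maximal finite normal subgroup of $M'$, and $M/C$ and $M'/C$ are both infinite cyclic or both infinite dihedral. Let $z'\in M'$ project to a generator of the translation subgroup of $M'/C$, with $z\in Cz'^{\kappa}$ and $\kappa>0$. The two nice embeddings induce injections in both directions between the finite quotients by $p$-th powers, so these injections are bijective. Thus $M'$ is generated by $M$ and the $p$-th powers, which gives $\gcd(\kappa,p)=1$. In particular $\kappa$ is prime to $2m$, where $m=((\#C)!)^2$.

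Let $w=z'^m$. The computation in the proof of Lemma \ref{periodic}(4) shows that $z^m=w^\kappa$, and that $w$ commutes with the elements of $M'$ that project to translations and is inverted by the others. As $\kappa$ is prime to $m$, the inclusion induces a surjection $M/\langle z^m\rangle\to M'/\langle w\rangle$. It is an isomorphism, since the two groups have the same finite order.

For $j\ge0$, define $\iota_j:M\to M'$ as follows. In the first case, it is the identity on $C$ and sends $z$ to $w^{2j}z$. In the second case, it is the identity on $A_1$ and conjugation by $w^j$ on $A_2$. In both cases $\iota_j$ agrees with the inclusion modulo $\langle w\rangle$, and $\iota_j(z^m)=w^{\kappa+2mj}$. By Dirichlet's theorem, there are $j_n\to\infty$ with $\kappa+2mj_n$ prime. Let $\U$ be a non-principal ultrafilter on $\mathbb N$, and let $\iota=(\iota_{j_n}):M\to M'^{\,\U}$.

We claim that $\iota$ is elementary. Its restriction $\langle z^m\rangle\to\langle w\rangle^\U$ is the map $\Z\to\Z^\U$ sending $1$ to an infinite prime. This map is elementary, because it is injective and preserves divisibility and non-divisibility by each integer, and $(\Z,+)$ eliminates quantifiers once divisibility predicates are added. Moreover $\iota$ induces an isomorphism between the finite quotients by these subgroups. Using a transversal $(g_i)_{i\le d}$ of $\langle z^m\rangle$ in $M$ and its image by $\iota$, identify $M$ with $\Z\times\{1,\dots,d\}$ and $M'^{\,\U}$ with $\Z^\U\times\{1,\dots,d\}$. Both multiplications have the form
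\[(a,i)(b,k)=(a+\varepsilon_ib+c_{ik},\ \mu(i,k)),\]
with the same signs $\varepsilon_i$, the same function $\mu$, and parameters $c_{ik}$ that correspond under $\iota$. This proves the claim.

On each incident edge group, $\iota$ differs from the inclusion $M\subset M'\subset M'^{\,\U}$ by an inner automorphism of $M'^{\,\U}$. So replacing $M$ with $M'^{\,\U}$ in $\Delta$ by means of $\iota$, and replacing $M'$ with $M'^{\,\U}$ in $\Delta'$, give isomorphic fundamental groups. By Theorem \ref{graphs}, both $G$ and $G'$ embed elementarily in this group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $(2)\Rightarrow(1)$ is trivial, and $(1)\Rightarrow(3)$ is given by Theorem \ref{andre}. By Theorem \ref{large} and Proposition \ref{small}, a virtually free group is elementarily equivalent to all its multiple legal extensions. This gives $(3)\Rightarrow(2)$.
\end{proof}

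\subsection{Homogeneity}
Following the method of \cite{And18,AP25}, we find two tuples that become automorphic in a legal large extension.

\begin{proof}[Proof of Theorem \ref{homog}]
Let $C=(\Z/2\Z)^5$, with basis $(e_i)_{i\in\Z/5\Z}$ permuted by the symmetric group $S_5$. Let $W=\langle a\rangle\ast\langle b\rangle=\Z/5\Z\ast\Z/2\Z$. Define an epimorphism $\psi:W\to S_5$ by $\psi(a):i\mapsto i+1$ and $\psi(b)=(0\ 1)$, and set $G=C\rtimes_\psi W$. As $C$ is the maximal finite normal subgroup of $G$, the group $G'=C\rtimes(W\ast\langle t\rangle)$, where $\psi(t)=1$, is a legal large extension of $G$.

Let $\sigma\in S_5$ be the map $i\mapsto2i$. Choose $g\in W$ with $\psi(g)=\sigma$, and set $u=tg$ and $b'=ubu^{-1}$. Then $W\ast\langle t\rangle=\langle a\rangle\ast\langle b'\rangle\ast\langle u\rangle$. The permutations $\psi(a)$ and $\psi(b')=(0\ 2)$ generate $S_5$, so some $w\in\langle a,b'\rangle$ satisfies $\psi(w)=\sigma^{-1}$. The assignment $a\mapsto a^2$, $b\mapsto b'$, $t\mapsto wu$ defines an automorphism $\theta$ of $W\ast\langle t\rangle$ with $\psi(\theta(x))=\sigma\psi(x)\sigma^{-1}$ for all $x$. It extends to $G'$ by acting as $\sigma$ on $C$. This automorphism sends $(a,e_0)$ to $(a^2,e_0)$. By Theorem \ref{large}, these pairs satisfy the same formulas in $G$.

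Suppose that an automorphism of $G$ sends $(a,e_0)$ to $(a^2,e_0)$. Since $e_i=a^ie_0a^{-i}$, it acts on $C$ as $\sigma$. It induces an automorphism of $W=\langle a\rangle\ast\langle b\rangle$ that preserves $\langle a\rangle$, and therefore sends $b$ to $a^iba^{-i}$ for some $i$. Comparing the actions on $C$ gives $(0\ 2)=\sigma\psi(b)\sigma^{-1}=(i\ \ i{+}1)$, which is false. So $G$ is not homogeneous.
\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{GLP94}
\bibitem[And18]{And18} S. Andr\'e, \emph{Virtually free groups are almost homogeneous}, arXiv:1810.11200.
\bibitem[And19]{And19} S. Andr\'e, \emph{On Tarski's problem for virtually free groups}, arXiv:1910.08464.
\bibitem[And21]{And21} S. Andr\'e, \emph{Co-Hopfian virtually free groups and elementary equivalence}, arXiv:2112.04072.
\bibitem[AF22]{AF22} S. Andr\'e and J. Fruchter, \emph{Formal solutions and the first-order theory of acylindrically hyperbolic groups}, J. Lond. Math. Soc. (2) 105 (2022), 1012--1072.
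\bibitem[AP24]{AP24} S. Andr\'e and G. Paolini, \emph{Around first-order rigidity of Coxeter groups}, arXiv:2407.01164.
\bibitem[AP25]{AP25} S. Andr\'e and G. Paolini, \emph{Homogeneity in Coxeter groups and split crystallographic groups}, arXiv:2504.18354.
\bibitem[CK90]{CK90} C. C. Chang and H. J. Keisler, \emph{Model theory}, third edition, North-Holland, 1990.
\bibitem[Deb26]{Deb26} C. Debruille, \emph{Elementarily bounded groups}, arXiv:2612.32379.
\bibitem[GLP94]{GLP94} D. Gaboriau, G. Levitt and F. Paulin, \emph{Pseudogroups of isometries of $\R$ and Rips' theorem on free actions on $\R$-trees}, Israel J. Math. 87 (1994), 403--428.
\bibitem[Gui08]{Gui08} V. Guirardel, \emph{Actions of finitely generated groups on $\R$-trees}, Ann. Inst. Fourier 58 (2008), 159--211.
\bibitem[GL11]{GL11} V. Guirardel and G. Levitt, \emph{Trees of cylinders and canonical splittings}, Geom. Topol. 15 (2011), 977--1012.
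\bibitem[KM06]{KM06} O. Kharlampovich and A. Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006), 451--552.
\bibitem[Mer66]{Mer66} Yu. I. Merzlyakov, \emph{Positive formulae on free groups}, Algebra i Logika 5 (1966), no. 4, 25--42.
\bibitem[Rey11]{Rey11} P. Reynolds, \emph{On indecomposable trees in the boundary of outer space}, Geom. Dedicata 153 (2011), 59--71.
\bibitem[RS94]{RS94} E. Rips and Z. Sela, \emph{Structure and rigidity in hyperbolic groups I}, Geom. Funct. Anal. 4 (1994), 337--371.
\bibitem[Sel06]{Sel06} Z. Sela, \emph{Diophantine geometry over groups VI: The elementary theory of a free group}, Geom. Funct. Anal. 16 (2006), 707--730.
\bibitem[Sel10]{Sel10} Z. Sela, \emph{Diophantine geometry over groups X: The elementary theory of free products of groups}, arXiv:1012.0044.
\bibitem[WR19]{WR19} R. Weidmann and C. Reinfeldt, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal 26 (2019), 119--208.
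\end{thebibliography}

\end{document}
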